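\documentclass[12pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[subsection]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lemma}[thrm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{ex}[thrm]{Example}

\def\bA{\mathbb{A}}
\def\bC{\mathbb{C}}
\def\bG{\mathbb{G}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cO{\mathcal{O}}
\def\ra{\rightarrow}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}

\numberwithin{equation}{subsection}

\title[Algebraic structures on $\bC^n$ and Galois conjugation]{Algebraic structures on $\bC^n$ and Galois conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that being biholomorphic to $\bC^n$ is not an algebraic property of a complex variety. For every automorphism $\sigma$ of $\bC$ other than the identity and complex conjugation, and for every $n\ge 24$, we construct a variety biholomorphic to $\bC^n$ whose conjugate by $\sigma$ is not Stein. One example is defined over $\bQ(\sqrt2)$. Over any number field, the set of archimedean places at which a variety becomes a Euclidean space can be prescribed arbitrarily. The proof uses a modification of Nagata's action to reduce the problem to the complement of a nodal curve in a rational surface, where theorems of Ueda and Koike apply. We also construct polynomial automorphisms which are holomorphically conjugate to a translation, and which lose this property when $\sigma$ is applied to their coefficients.
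\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The question} Let $X$ be a complex algebraic variety whose underlying complex manifold $X^{an}$ is biholomorphic to $\bC^n$. If $n\le 2$, then $X$ is isomorphic to $\bA^n$; for $n=2$ this follows from a theorem of Ramanujam \cite{Ra}. The problem of describing such varieties in higher dimension goes back to Hirzebruch's questions on compactifications of $\bC^n$ \cite{Hi}. See \cite{Za} for the affine case, and \cite{ABH} for a recent survey of comparison problems between algebraic and analytic geometry.

For a field automorphism $\sigma$ of $\bC$, let $X^\sigma$ be the variety obtained by applying $\sigma$ to the coefficients of the equations of $X$. A description in terms of algebraic geometry alone cannot tell $X$ from $X^\sigma$. So one has to ask first: {\it is $X^\sigma$ again biholomorphic to $\bC^n$?} We do not know whether the question has appeared in print in this form.

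The answer is negative for every $\sigma$ which is not continuous:

\begin{thrm}\label{thrmMain}
Let $\sigma$ be an automorphism of $\bC$ different from the identity and from complex conjugation. Let $n\ge 24$. There exists a smooth quasi-affine complex variety $X$ such that:
\begin{enumerate}
\item $X$ is biholomorphic to $\bC^n$;
\item $X^\sigma$ is diffeomorphic to $\bR^{2n}$, but it is not Stein, and $H^1((X^\sigma)^{an},\cO)\neq0$.
\end{enumerate}
\end{thrm}

The two excluded automorphisms do preserve the property of being biholomorphic to $\bC^n$. Conjugate varieties with different topology were found by Serre \cite{Se}, see also \cite{Ch, BCG}. In Theorem \ref{thrmMain} the two varieties are diffeomorphic and contractible, and the difference lies in their function theory.

The variety $X$ is not affine, since conjugates of affine varieties are Stein. The first Stein variety which is not affine is Serre's algebraic structure on $(\bC^*)^2$, see \cite[VI.3]{Ha}. Quasi-affine examples are due to Neeman \cite{Ne}. We do not answer the question above for affine $X$, nor for $3\le n\le 23$.

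\subsection{Number fields} Transcendental coefficients are not needed. In \ref{subEx} we write down a variety over $\bQ(\sqrt2)$ which is biholomorphic to $\bC^{24}$ at one real place and is not Stein at the other. More generally, there is no relation at all between different archimedean places:

\begin{thrm}\label{thrmPlaces}
Let $K$ be a number field and $\Sigma$ a set of archimedean places of $K$. There exists a smooth quasi-projective $K$-variety $X$, of some dimension $n>0$, such that for every embedding $\iota:K\ra\bC$:
\begin{enumerate}
\item $X\otimes_{K,\iota}\bC$ is biholomorphic to $\bC^n$ if the place of $\iota$ is in $\Sigma$;
\item $X\otimes_{K,\iota}\bC$ is not Stein otherwise.
\end{enumerate}
\end{thrm}

\subsection{Reduction to a surface} Blow up nine smooth points of a plane cubic, and let $U$ be the complement of the strict transform of the cubic. We attach to $U$, by a construction which commutes with field automorphisms, a variety $X$ of dimension $24$ such that
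$$
U\text{ is Stein}\iff X\text{ is Stein}\iff X^{an}\cong\bC^{24},
$$
see Theorem \ref{thrmTransfer}. This equivalence is the main point of the article.

The construction starts from the linear action of $\bG_a^6$ on $\bA^{18}$ attached to the nine points. Such actions, and their relation with blow-ups, come from the work of Nagata \cite{Na} on Hilbert's fourteenth problem, see also Steinberg \cite{St} and Mukai \cite{Mu}. We add six variables to make the action free. That quotients of affine space by free unipotent actions need not be Stein is due to Winkelmann \cite{Wi}, and these quotients were studied systematically by Asok-Doran \cite{AD}. Ours is arranged so that it is affine away from one fiber of a regular function, and so that this fiber is governed by $U$.

For a nodal cubic, the function theory of $U$ was studied by Ueda \cite{Ue} and Koike \cite{Ko}. It depends on the absolute value of a number $q\in\bC^*$ attached to the nine points. It is a direct consequence of their theorems that the Stein property of surfaces is not preserved by conjugation, and we claim no novelty for this. For a related phenomenon near smooth cubics, see Filip-Tosatti \cite{FT}.

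\subsection{Other results} The same varieties give a statement which involves only polynomials:

\begin{thrm}\label{thrmAut}
Let $\sigma$ be as in Theorem \ref{thrmMain} and let $n\ge25$. There exists a polynomial automorphism $\phi$ of $\bC^n$ such that:
\begin{enumerate}
\item $\phi$ is conjugate to the translation $(z_1,z_2,\ldots,z_n)\mapsto(z_1+1,z_2,\ldots,z_n)$ by a holomorphic automorphism of $\bC^n$;
\item no entire function $s$ satisfies $s\circ\phi^\sigma=s+1$. In particular, $\phi^\sigma$ is not holomorphically conjugate to a translation.
\end{enumerate}
\end{thrm}

\section{Torsors and Stein manifolds}

This section contains the general facts on which the construction rests.

\subsection{Notation} Throughout, $k$ is a field of characteristic zero. A {\bf variety} is a separated, geometrically integral scheme of finite type over $k$. Torsors are locally trivial in the Zariski topology. Analytic terms applied to a complex variety $X$ refer to $X^{an}$. We write psh for plurisubharmonic.

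We use the following standard results, see \cite{Gr, De}.
\begin{itemize}
\item A complex manifold is Stein if and only if it has a smooth strictly psh exhaustion function.
\item A complex manifold is Stein if it has a smooth exhaustion function which is strictly psh outside a compact set, and it has no compact analytic subset of positive dimension.
\item Products and closed submanifolds of Stein manifolds are Stein. So are total spaces of holomorphic vector bundles over them.
\item On a Stein manifold $H^1(\cO)=0$, and holomorphic functions on closed submanifolds extend.
\end{itemize}

\subsection{Torsors} The first lemma is a special case of results of Matsushima-Morimoto \cite{MM}.

\begin{lemma}\label{lemTorus}
Let $p:Y\ra U$ be a torsor under $T=\bG_m^r$ over a smooth complex variety. Then $Y$ is Stein if and only if $U$ is Stein.
\end{lemma}
\begin{proof}
Let $L_1,\ldots,L_r$ be the associated line bundles. Then $Y$ is a closed submanifold of the total space of $\bigoplus_i (L_i\oplus L_i^{-1})$. So $Y$ is Stein if $U$ is.

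Conversely, suppose that $Y$ is Stein. Let $D\subset U$ be closed and discrete, and let $h:D\ra\bC$ be any function. Extend $h\circ p$ from the closed submanifold $p^{-1}(D)$ to a holomorphic function on $Y$, and average it over the maximal compact subgroup of $T$. The result is holomorphic, hence $T$-invariant. It descends to a holomorphic function on $U$ which extends $h$. Thus $U$ is holomorphically convex and holomorphically separable, that is, Stein.
\end{proof}

\begin{lemma}\label{lemUni}
Let $G=\bG_a^r$. Let $W\ra Z$ be a $G$-torsor over a $k$-variety, with $W\cong\bA^n$. Set $X=Z\times G$.
\begin{enumerate}
\item $Z$ and $X$ are smooth and quasi-affine.
\item If $k=\bC$, then $X$ is diffeomorphic to $\bR^{2n}$, and the following are equivalent:
\begin{enumerate}
\item $Z$ is Stein;
\item $X$ is Stein;
\item $H^1(X^{an},\cO)=0$;
\item $X$ is biholomorphic to $\bC^n$.
\end{enumerate}
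\end{enumerate}
\end{lemma}
\begin{proof}
(1) Smoothness follows from local triviality. The inverse image in $W$ of a prime divisor of $Z$ is the zero set of an irreducible polynomial. This polynomial is semi-invariant under $G$. It is therefore invariant, since $G$ has no non-trivial characters, and it descends to $Z$. So every divisor on $Z$ is principal. The complement of a non-empty affine open subset of $Z$ is empty or of pure codimension one. Hence $Z$ is covered by affine open sets of the form $\{h\ne0\}$ with $h\in\cO(Z)$. This means that $Z$ is quasi-affine.

(2) A section of $W\ra Z$ identifies $W$ with $X$. A $C^\infty$ section exists by a partition of unity, and this gives the diffeomorphism. The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are clear. Assume (c). The projection $X\ra Z$ has a section, so $H^1(Z^{an},\cO)=0$. Hence $W\ra Z$ has a holomorphic section, and (d) follows. Finally (d)$\Rightarrow$(a), since $Z\times\{0\}$ is a closed submanifold of $X$.
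\end{proof}

\subsection{Gluing criterion} In the next statement one of the two open sets is only assumed to be Stein. The other is affine, which allows us to clear the denominators of its functions.

\begin{prop}\label{propGlue}
Let $Z$ be a smooth quasi-affine complex variety and $f$ a regular function on $Z$. Suppose that $Z_0=\{f\ne0\}$ is Stein and that $Z_1=\{f\ne1\}$ is affine. Then $Z$ is Stein.
\end{prop}
\begin{proof}
The ring of regular functions on $Z_1$ is $\cO(Z)[1/(f-1)]$. So there are $h_1,\ldots,h_r\in\cO(Z)$ such that $(h_1,\ldots,h_r,1/(f-1))$ is a closed embedding of $Z_1$. Since $Z$ is quasi-affine, after adding more functions we can also assume that $(h_1,\ldots,h_r)$ is an immersion of $Z$. Then
$$
\rho=|h_1|^2+\ldots+|h_r|^2
$$
is strictly psh on $Z$, and it is proper on the closed set $A=\{|f-1|\ge 1/4\}$.

Let $\psi$ be a smooth strictly psh exhaustion function of $Z_0$. The closed set
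$$
B=\{1/4\le|f-1|\le1/2\}
$$
lies in $A\cap Z_0$. Thus $\psi$ is bounded on the compact set $B\cap\{\rho\le R\}$ for every $R$. Choose a smooth convex function $\chi:[0,\infty)\ra\bR$ with $\chi'>0$ and $\chi(R)\ge R$, growing so fast that
$$
\chi\circ\rho\ge\psi+1\quad\text{on }B.
$$

Let $M(a,b)$ be a regularized maximum, see \cite[I.5.18]{De}. It is smooth, satisfies $M(a,b)\ge\max(a,b)$ with equality if $|a-b|\ge1$, and sends a pair of strictly psh functions to a strictly psh function. Define
$$
\varphi=\begin{cases}
M(\psi,\chi\circ\rho)&\text{on }\{|f-1|<1/2\},\\
\chi\circ\rho&\text{on }\{|f-1|>1/4\}.
\end{cases}
$$
The two expressions agree on the overlap, which is contained in $B$. So $\varphi$ is smooth and strictly psh on $Z$. The closed set $\{\varphi\le R\}$ is contained in the union of the compact sets $\{\psi\le R\}$ and $A\cap\{\rho\le R\}$. Hence $\varphi$ is an exhaustion function.
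\end{proof}

\section{From surfaces to Euclidean space}

In this section we construct the variety $X$ attached to nine points on a plane cubic.

\subsection{Configurations}

\begin{defn}
A {\bf configuration} over $k$ consists of a geometrically irreducible cubic form $c$ on $k^3$ and of vectors $a_1,\ldots,a_9\in k^3$ which represent distinct smooth points $p_1,\ldots,p_9$ of the curve $C_0=\{c=0\}\subset\bP^2$.
\end{defn}

Fix a configuration. Let $S$ be the blow-up of $\bP^2$ at the nine points, $E_1,\ldots,E_9$ the exceptional curves, and $C\cong C_0$ the strict transform of the cubic. Set
$$
U=S\setminus C .
$$
No four of the points are collinear. Hence every $a_i$ is part of a basis of $k^3$ formed by three of the nine vectors.

\subsection{Nagata's action} The group
$$
G=\Big\{g\in\bG_a^9\;\Big|\;\sum_i g_ia_i=0\Big\}\cong\bG_a^6
$$
and the torus $T=\bG_m^{10}$, with coordinates $\tau_0,\ldots,\tau_9$, act on $\bA^{18}$ by
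$$
g\cdot(x_i,y_i)_i=(x_i,\;y_i+g_ix_i)_i,\qquad
\tau\cdot(x_i,y_i)_i=(\tau_ix_i,\;\tau_0\tau_iy_i)_i ,
$$
where $i$ runs from $1$ to $9$. The torus normalizes $G$. Define
\begin{equation}\label{eqF}
\ell(x,y)=\sum_{i=1}^9\frac{y_i}{x_i}\,a_i,\qquad F(x,y)=(x_1\cdots x_9)^2\,c(\ell(x,y)).
\end{equation}
Both $\ell$ and $F$ are $G$-invariant. Under $T$, the function $F$ is multiplied by the primitive character $\tau_0^3(\tau_1\cdots\tau_9)^2$.

\begin{lemma}\label{lemF}
$F$ is a polynomial, and it lies in the ideal $(x_i,x_j)$ for all $i\ne j$.
\end{lemma}
\begin{proof}
Since $c(a_i)=0$, the cubic form $c(\sum_i\xi_ia_i)$ contains none of the monomials $\xi_i^3$. So $F$ is a linear combination of monomials $\prod_i y_i^{e_i}x_i^{2-e_i}$ with $0\le e_i\le2$ and $\sum_ie_i=3$. In each of them at most one $e_i$ equals $2$.
\end{proof}

Let $\Omega=\{F\ne0\}\subset\bA^{18}$. The following is a geometric form of the relation between Nagata's invariants and the Cox ring of $S$, cf. \cite{Na, Mu}.

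\begin{prop}\label{propNagata}
There are morphisms $\Omega\ra Y\ra U$ such that the first is a $G$-torsor and the second is a $T$-torsor for the induced action. The inverse image of $U\setminus E_i$ in $Y$ is $\{x_i\ne0\}$.
\end{prop}
\begin{proof}
Set
$$
\Omega_i=\Omega\cap\{x_m\ne0\text{ for all }m\ne i\},\qquad U_i=U\setminus\bigcup_{m\ne i}E_m .
$$
The $U_i$ cover $U$, and the $\Omega_i$ cover $\Omega$ by Lemma \ref{lemF}. Note that $U_i$ is the complement of the strict transform of $C_0$ in the blow-up of $\bP^2$ at $p_i$ alone.

Fix $i$, and choose $j,l$ such that $a_i,a_j,a_l$ is a basis. The six coordinates $g_m$ with $m\notin\{i,j,l\}$ identify $G$ with $\bG_a^6$. Therefore the action gives an isomorphism $G\times Y_i\cong\Omega_i$, where
$$
Y_i=\Omega_i\cap\{y_m=0\text{ for all }m\notin\{i,j,l\}\}.
$$
The set $Y_i$ is $T$-stable. Using the eight coordinates $\tau_m$ with $m\notin\{0,i\}$, we write it as the product of $\bG_m^8$ with its subset on which $x_m=1$ for all $m\ne i$. This subset is the open set $\{F\ne0\}$ of the space $\bA^4$ with coordinates $(x_i,y_i,y_j,y_l)$. The remaining two-dimensional torus acts on this $\bA^4$ with weights $(\tau_i,\tau_0\tau_i,\tau_0,\tau_0)$, and there
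$$
x_i\ell=y_ia_i+x_iy_ja_j+x_iy_la_l,\qquad F=\frac{c(x_i\ell)}{x_i}.
$$

This is the usual quotient presentation of the blow-up of $\bP^2$ at $p_i$. That is, the open set where $(x_i,y_i)\ne(0,0)$ and $(y_j,y_l)\ne(0,0)$ is a $\bG_m^2$-torsor over the blow-up, the map to $\bP^2$ is $[x_i\ell]$, and the exceptional curve is $\{x_i=0\}$. As $p_i$ is a smooth point of $C_0$, the polynomial $F$ is the equation of the strict transform. Moreover, $F$ vanishes on the two excluded planes. On $\{y_j=y_l=0\}$ this holds because $c(a_i)=0$. On $\{x_i=y_i=0\}$ it holds because
$$
F|_{x_i=0}=y_i^2\cdot dc_{a_i}(y_ja_j+y_la_l).
$$
Hence $Y_i\ra U_i$ is a $T$-torsor.

The quotients $\Omega_i/G=Y_i$ glue to a scheme $Y$ with an action of $T$. For $i\ne m$, the intersection $\Omega_i\cap\Omega_m$ is the locus in $\Omega$ where no coordinate of $x$ vanishes. In both charts it is the inverse image of $U_i\cap U_m=\bP^2\setminus C_0$, and in both charts the map is $[\ell]$. So the $T$-torsors glue to a $T$-torsor $Y\ra U$. The last claim is clear in each chart.
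\end{proof}

\subsection{A free action}\label{subFree} Let $W=\bA^{18}\times G\cong\bA^{24}$, with points $(x,y,t)$. Since $F$ is invariant, the formula
\begin{equation}\label{eqAct}
g\cdot(x,y,t)=\big(g\cdot(x,y),\;t+(1-F(x,y))\,g\big)
\end{equation}
defines an action of $G$ on $W$. Let $Y'\subset Y$ be the closed subset $\{F=1\}$.

\begin{prop}\label{propZ}
The action (\ref{eqAct}) makes $W$ a $G$-torsor over a variety $Z$. Let $f$ be the function on $Z$ induced by $F$. Then:
\begin{enumerate}
\item $Z_1=\{f\ne1\}$ is affine;
\item $Z_0=\{f\ne0\}$ is a $G$-torsor over $Y$;
\item $f^{-1}(1)\cong Y'\times G$.
\end{enumerate}
\end{prop}
\begin{proof}
The $G$-stable open sets $W_0=\{F\ne0\}$ and $W_1=\{F\ne1\}$ cover $W$.

The morphism $t/(1-F):W_1\ra G$ is equivariant. So $W_1$ is the trivial $G$-torsor over the affine variety $Z_1=W_1\cap\{t=0\}$.

We have $W_0=\Omega\times G$. Choose sections $s_\alpha:V_\alpha\ra\Omega$ over an open cover of $Y$, with $s_\alpha=g_{\alpha\beta}\cdot s_\beta$. The map $(g,\eta,t)\mapsto g\cdot(s_\alpha(\eta),t)$ identifies $G\times V_\alpha\times G$ with the part of $W_0$ above $V_\alpha$. So $W_0$ is a $G$-torsor over the scheme $Z_0$ obtained by gluing the $V_\alpha\times G$ via
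$$
t_\beta=t_\alpha-(1-F)\,g_{\alpha\beta}.
$$
These transition maps are translations, and they are trivial where $F=1$. This gives (2) and (3).

The two quotients glue along the quotient of $W_0\cap W_1$ to a scheme $Z$. The morphism $f:Z\ra\bA^1$ is separated above $\bA^1\setminus\{0\}$ and above $\bA^1\setminus\{1\}$. So $Z$ is separated, and it is a variety.
\end{proof}

\begin{defn}
The {\bf variety of the configuration} is $X=Z\times G$.
\end{defn}

It has dimension $24$, and it is smooth and quasi-affine by Lemma \ref{lemUni}. Every step of the construction commutes with base change along an embedding of fields. In particular, for $k=\bC$, the conjugate $X^\sigma$ is the variety of the conjugate configuration.

\subsection{Conclusion}

\begin{thrm}\label{thrmTransfer}
Let $X$ be the variety of a configuration over $\bC$. Then $X$ is diffeomorphic to $\bR^{48}$, and the following are equivalent:
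\begin{enumerate}
\item $U$ is Stein;
\item $X$ is Stein;
\item $H^1(X^{an},\cO)=0$;
\item $X$ is biholomorphic to $\bC^{24}$.
\end{enumerate}
\end{thrm}
\begin{proof}
By Lemma \ref{lemUni}, it is enough to show that $U$ is Stein if and only if $Z$ is.

Suppose $U$ is Stein. Then $Y$ is Stein, by Proposition \ref{propNagata} and Lemma \ref{lemTorus}. Hence the $G$-torsor $Z_0\ra Y$ is holomorphically trivial, and $Z_0$ is Stein. Since $Z$ is quasi-affine and $Z_1$ is affine, $Z$ is Stein by Proposition \ref{propGlue}.

Suppose $Z$ is Stein. The function $F:Y\ra\bG_m$ is equivariant with respect to a primitive character of $T$. So $Y'\ra U$ is a torsor under the kernel of this character, which is isomorphic to $\bG_m^9$. By Proposition \ref{propZ} (3), $Y'$ is a closed submanifold of $Z$, hence Stein. So $U$ is Stein by Lemma \ref{lemTorus}.
\end{proof}

\section{Nine points on a nodal cubic}

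In this section $k=\bC$. We recall what is known about the surface $U$ when the cubic has a node, and we apply Theorem \ref{thrmTransfer}.

\subsection{Line bundles} Let $C$ be a rational curve with one node, obtained from $\bP^1$ by identifying $0$ and $\infty$. Its smooth locus is $\bC^*$. A rational function on $\bP^1$ with divisor $\sum_jn_j[z_j]$ supported in $\bC^*$ has values at $0$ and $\infty$ whose ratio is $\prod_jz_j^{n_j}$. Hence
$$
\mu:\Pic(C)\ra\bC^*,\qquad \cO_C\Big(\sum_jn_j[z_j]\Big)\mapsto\prod_jz_j^{n_j}
$$
is a well-defined homomorphism, and it is an isomorphism on line bundles of degree zero. A line bundle $L$ of degree zero is the flat bundle with holonomy $\mu(L)$ along one of the two generators of $\pi_1(C)=\bZ$.

Consider now a configuration with $C_0$ nodal. Choose the coordinate on the normalization of $C_0$ such that $0$ and $\infty$ lie over the node and such that $1$ is a flex. Then $\mu(\cO_{C_0}(1))=1$. Let $\lambda_i\in\bC^*$ be the coordinate of $p_i$. We call the $\lambda_i$ the {\bf parameters} of the configuration, and we set
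$$
q=\lambda_1\cdots\lambda_9 .
$$

\begin{ex}\label{exStd}
Let $\lambda=(\lambda_1,\ldots,\lambda_9)$ consist of distinct non-zero elements of a subfield of $\bC$. Take
$$
c(u,v,w)=u^3-v^3-uvw,\qquad a_i=(\lambda_i^2,\;\lambda_i,\;\lambda_i^3-1).
$$
The map $z\mapsto(z^2:z:z^3-1)$ is the normalization of this cubic. It sends $0$ and $\infty$ to the node $(0:0:1)$. The point $z=1$ is a flex, since $w-3u+3v$ pulls back to $(z-1)^3$. So we get a configuration over that subfield with parameters $\lambda_i$. We denote its variety by $X_\lambda$.
\end{ex}

\begin{lemma}\label{lemPic}$\quad$
\begin{enumerate}
\item The line bundle $\cO_S(C)|_C$ has degree zero, and its image under $\mu$ is $q^{-1}$.
\item If $\lambda_1,\ldots,\lambda_9$ are multiplicatively independent, then $U$ contains no complete curve.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H$ be the class of a line. The restriction to $C$ of the class $eH-\sum_in_iE_i$ has degree $3e-\sum_in_i$, and its image under $\mu$ is $\prod_i\lambda_i^{-n_i}$. Taking $e=3$ and $n_i=1$ gives (1). The class of a complete curve in $U$ restricts trivially to $C$. Under the hypothesis of (2) this forces all $n_i$, and then $e$, to vanish. But a curve on a projective surface has non-zero class.
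\end{proof}

\subsection{Neighborhoods of a nodal curve}

\begin{defn}
A complex number $q$ is {\bf Diophantine} if $|q|=1$ and there exist $\epsilon,r>0$ such that $|q^m-1|\ge\epsilon\, m^{-r}$ for all integers $m\ge1$.
\end{defn}

This condition is unchanged if $q$ is replaced by $q^{-1}$. Almost every point of the unit circle is Diophantine, by the Borel-Cantelli lemma. An algebraic number of absolute value one which is not a root of unity is Diophantine, by Baker's lower bound for linear forms in logarithms \cite[Theorem 3.1]{Ba}.

We use the following two theorems.

\begin{thrm}\label{thrmUK}
Let $C$ be a rational curve with one node on a smooth complex surface. Assume that $N=\cO(C)|_C$ has degree zero, and let $\alpha=\mu(N)$.
\begin{enumerate}
\item {\rm (Ueda \cite{Ue})} If $|\alpha|\ne1$, then there are a neighborhood $V$ of $C$ and a smooth strictly psh function on $V\setminus C$ which tends to $+\infty$ along $C$.
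\item {\rm (Koike \cite{Ko})} If $\alpha$ is Diophantine, then $\cO(C)$ is unitary flat on a neighborhood $V$ of $C$. That is, there are holomorphic local equations $w_j$ of $C$ on an open cover of $V$ whose ratios $w_j/w_l$ are locally constant of absolute value one.
\end{enumerate}
\end{thrm}

The result of \cite{Ko} applies to more general curves with nodes, under additional hypotheses which hold automatically here. Namely, $N$ is trivial on the normalization, and for $m\ge1$ the non-trivial flat bundle $N^{-m}$ has vanishing $H^1$ on $C$, both as a local system and as a coherent sheaf. In particular all the obstruction classes of Ueda vanish.

\subsection{Conclusion}

\begin{thrm}\label{thrmDich}
Let $X$ be the variety of a configuration on a nodal cubic, with parameters $\lambda_i$ and $q=\lambda_1\cdots\lambda_9$.
\begin{enumerate}
\item If the $\lambda_i$ are multiplicatively independent and $|q|\ne1$, then $X$ is biholomorphic to $\bC^{24}$.
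\item If $q$ is Diophantine, then $X$ is not Stein and $H^1(X^{an},\cO)\ne0$.
\end{enumerate}
\end{thrm}
\begin{proof}
By Theorem \ref{thrmTransfer}, we have to decide whether $U$ is Stein. By Lemma \ref{lemPic} (1), Theorem \ref{thrmUK} applies with $\alpha=q^{-1}$.

(1) By Theorem \ref{thrmUK} (1), $U$ has a smooth exhaustion function which is strictly psh outside a compact set. By Chow's theorem and Lemma \ref{lemPic} (2), it has no compact analytic subset of positive dimension. So $U$ is Stein.

(2) Let $V$ and $w_j$ be as in Theorem \ref{thrmUK} (2). The $|w_j|$ glue to a continuous function $|w|$ on $V$ with zero set $C$. Choose an open neighborhood $V'\Subset V$ of $C$. For small $\delta>0$, the set $L=V'\cap\{|w|=\delta\}$ is a non-empty compact subset of $U$. Suppose that $\psi$ is a smooth strictly psh function on $U$, and let $p$ be a point where $\psi|_L$ is maximal. Near $p$, the analytic curve $\{w_j=w_j(p)\}$ lies in $L$. So there is a non-constant holomorphic disc in $L$ centered at $p$. By the maximum principle $\psi$ is constant on this disc, which is impossible for a strictly psh function. So $U$ is not Stein.
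\end{proof}

\section{Conjugate varieties}

It remains to choose the parameters so that conjugation moves $q$ onto the unit circle.

\subsection{Choice of parameters}

\begin{lemma}\label{lemPar}
Let $q\in\bC^*$ be a number which is not a root of unity. There are multiplicatively independent $\lambda_1,\ldots,\lambda_9\in\bQ(q)^*$ with product $q$.
\end{lemma}
\begin{proof}
In the $\bQ$-vector space $\bC^*\otimes\bQ$ the prime numbers are linearly independent and $q$ is non-zero. So there are primes $\lambda_1,\ldots,\lambda_8$ such that $q,\lambda_1,\ldots,\lambda_8$ are independent. Take $\lambda_9=q/(\lambda_1\cdots\lambda_8)$.
\end{proof}

\begin{lemma}\label{lemSigma}
Let $\sigma$ be an automorphism of $\bC$ different from the identity and from complex conjugation. There exists $q\in\bC^*$ such that $|q|\ne1$ and $\sigma(q)$ is Diophantine.
\end{lemma}
\begin{proof}
Suppose not. Then $\sigma^{-1}$ sends the set $D$ of Diophantine numbers into the unit circle. Since $D$ has full measure, $D\cap zD^{-1}$ is non-empty for every $z$ on the circle. So every such $z$ is a product of two elements of $D$, and $\sigma^{-1}$ sends the whole circle into itself. Every real number is a rational multiple of $z+z^{-1}$ for some $z$ on the circle. Hence $\sigma^{-1}(\bR)\subset\bR$. A field endomorphism of $\bR$ preserves squares, hence the order, and so it is the identity. Thus $\sigma$ is the identity or complex conjugation, a contradiction.
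\end{proof}

\subsection{Proof of Theorem \ref{thrmMain}}\label{subPf} Choose $q$ by Lemma \ref{lemSigma}, and then $\lambda$ by Lemma \ref{lemPar}. By Theorem \ref{thrmDich} (1), the variety $X_\lambda$ of Example \ref{exStd} is biholomorphic to $\bC^{24}$. Its conjugate is $X_{\sigma(\lambda)}$, and the product of the $\sigma(\lambda_i)$ is the Diophantine number $\sigma(q)$. By Theorems \ref{thrmTransfer} and \ref{thrmDich} (2), the conjugate is diffeomorphic to $\bR^{48}$, is not Stein, and has $H^1(\cO)\ne0$.

For $n>24$ take $X=X_\lambda\times\bA^{n-24}$. Then $X_{\sigma(\lambda)}$ is a closed submanifold and a holomorphic retract of $X^\sigma$, so the conclusions persist. \qed

\subsection{Proof of Theorem \ref{thrmPlaces}} It is enough to construct, for each archimedean place $v$, a smooth quasi-projective $K$-variety $X_v$ which is not Stein at $v$ and is a Euclidean space at all other archimedean places. Indeed, one can then take $X=\bA^1\times\prod_{v\notin\Sigma}X_v$.

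View $K$ as a subfield of $\bC$ by an embedding which defines $v$. Let $L$ be the field generated by $K$ and its complex conjugate, and let $L_0=L\cap\bR$. Then $[L:L_0]\le2$. By weak approximation, there exists $b\in L_0$ such that:
\begin{itemize}
\item $b$ is not an algebraic integer;
\item $|b|<2$;
\item $|\kappa(b)|>2$ for every embedding $\kappa:L_0\ra\bC$ other than the inclusion.
\end{itemize}
Let $q$ satisfy $q+q^{-1}=b$, and let $K'=L(q)$. By the first condition, $q$ is not a root of unity. Choose $\lambda$ by Lemma \ref{lemPar}, and let $X_v=\Res_{K'/K}X_\lambda$ be the Weil restriction. It exists and is smooth and quasi-projective, because $X_\lambda$ is smooth and quasi-projective. For an embedding $\iota:K\ra\bC$,
$$
X_v\otimes_{K,\iota}\bC=\prod_{\kappa}X_{\kappa(\lambda)},
$$
where $\kappa$ runs over the embeddings $K'\ra\bC$ extending $\iota$.

We have $|\kappa(q)|=1$ if and only if $\kappa(b)\in[-2,2]$, that is, if and only if $\kappa$ is the inclusion on $L_0$. In that case $\kappa|_L$ is the inclusion or its complex conjugate, so $\iota$ defines $v$. Hence, if $\iota$ does not define $v$, every factor is biholomorphic to $\bC^{24}$ by Theorem \ref{thrmDich} (1).

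If $\iota$ defines $v$, then one of the $\kappa$ is the inclusion or its complex conjugate. For this $\kappa$, the algebraic number $\kappa(q)$ has absolute value one and is not a root of unity. So it is Diophantine. By Theorem \ref{thrmDich} (2) the corresponding factor is not Stein, and so neither is the product. \qed

\subsection{An example over $\bQ(\sqrt2)$}\label{subEx} Let $d=\pm\sqrt2$. Consider the configuration over $\bQ(\sqrt2)$ given by
$$
c(u,v,w)=v^2w-u^3-du^2w,\qquad a_{m-1}=(m^2-d,\;m^3-dm,\;1)\quad(m=2,\ldots,10).
$$
Its variety $X(d)$ is given explicitly by (\ref{eqF}) and (\ref{eqAct}).

\begin{prop}
$X(\sqrt2)$ is biholomorphic to $\bC^{24}$, and $X(-\sqrt2)$ is not Stein.
\end{prop}
\begin{proof}
Let $\theta^2=d$. The function $v/u$ is a coordinate on the normalization of the cubic. It takes the values $\pm\theta$ over the node, and the value $\infty$ at the flex $(0:1:0)$. So the parameters are
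$$
\frac{m+\theta}{m-\theta}\qquad(m=2,\ldots,10).
$$

We check that they are multiplicatively independent. The norm of $m\pm\theta$ from $\bQ(\theta)$ to $\bQ$ is $m^4-2$. For $m=2,\ldots,10$ its prime factorization is
$$
2\cdot7,\quad79,\quad2\cdot127,\quad7\cdot89,\quad2\cdot647,\quad2399,\quad2\cdot23\cdot89,\quad7\cdot937,\quad2\cdot4999 .
$$
Each of these numbers has an odd prime factor which divides none of the preceding ones. Choose a prime ideal above this factor which divides $m+\theta$. It does not divide $2\theta$, hence it does not divide $m-\theta$. So the $m$-th parameter has non-zero valuation there, while the preceding ones have valuation zero. This proves independence. In particular $q$ is not a root of unity.

For $d=\sqrt2$ take $\theta=2^{1/4}$. Every parameter is then real and greater than $1$, so $q>1$. For $d=-\sqrt2$ the number $\theta$ is purely imaginary. So $|q|=1$, and $q$ is Diophantine. Now apply Theorem \ref{thrmDich}.
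\end{proof}

\section{Other results}

We show that $X$ is the quotient of an affine space by a single flow, and we deduce Theorem \ref{thrmAut}.

\subsection{One-parameter groups} The last step of the next proof is the fiber product trick of Danielewski \cite{Da}.

\begin{prop}\label{propOne}
Let $X$ be the variety of a configuration over $\bC$ such that $U$ contains no complete curve. Then there exists a $\bG_a$-torsor $\bA^{25}\ra X$.
\end{prop}
\begin{proof}
Let $S_i$ be the blow-up of $\bP^2$ at the eight points other than $p_i$, and $C_i\subset S_i$ the strict transform of the cubic. Then $S_i\setminus C_i\cong U\setminus E_i$. The irreducible curve $C_i$ has self-intersection $1$ and meets every other curve on $S_i$. So it is ample by the Nakai-Moishezon criterion, and $U\setminus E_i$ is affine. The morphism $Z_0\ra Y\ra U$ is affine. By Proposition \ref{propNagata}, the open set $Z_0\cap\{x_i\ne0\}$ is therefore affine.

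By Lemma \ref{lemF}, $x_1$ and $x_2$ have no common zero on $Z_0$. So
$$
P_0=\{b_1x_1+b_2x_2=1\}\subset Z_0\times\bA^2
$$
is a $\bG_a$-torsor over $Z_0$. The functions $x_1,x_2$ generate the unit ideal of $\cO(P_0)$, and both open sets $P_0\cap\{x_i\ne0\}$ are affine. Hence $P_0$ is affine.

Let $\eta_0$ be the class of $P_0$ in the Zariski cohomology group
$$
H^1(Z_0,\cO)=H^1(Z,\cO)[1/f].
$$
For some $N$, the class $f^N\eta_0$ is the restriction of the class of a $\bG_a$-torsor $P\ra Z$. Since $f$ is a unit on $Z_0$, the part of $P$ above $Z_0$ is isomorphic to $P_0$ as a scheme. The part above $Z_1$ is affine too, because $Z_1$ is. Thus the morphism $P\ra\bA^1$ given by $f$ is affine, and so $P$ is affine.

The fiber product $P\times_ZW$ is a $G$-torsor over $P$ and a $\bG_a$-torsor over $W$. Both bases are affine, so both torsors are trivial. Therefore
$$
P\times G\cong W\times\bG_a\cong\bA^{25},
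$$
and $P\times G\ra Z\times G=X$ is the required torsor.
\end{proof}

\subsection{Proof of Theorem \ref{thrmAut}} Let $X=X_\lambda\times\bA^{n-25}$, with $\lambda$ as in \ref{subPf}. By Lemma \ref{lemPic} (2) and Proposition \ref{propOne}, there is a $\bG_a$-torsor $\bA^n\ra X$. Let $\phi$ be the action of $1\in\bG_a$.

Since $X$ is biholomorphic to $\bC^{n-1}$, this torsor is holomorphically trivial. This proves (1).

The automorphism $\phi^\sigma$ is the action of $1$ in the conjugate torsor $\bA^n\ra X^\sigma$. Suppose that an entire function $s$ satisfies $s\circ\phi^\sigma=s+1$. Using the conjugate action, set
$$
\tilde s(z)=\int_0^1s(u\cdot z)\,du .
$$
For $g\in\bC$ we have
$$
\frac{d}{dg}\,\tilde s(g\cdot z)=s((g+1)\cdot z)-s(g\cdot z)=1 .
$$
So $\tilde s(g\cdot z)=\tilde s(z)+g$. Hence $\tilde s^{-1}(0)$ is a closed submanifold of $\bC^n$ which maps biholomorphically onto $X^\sigma$. Then $X^\sigma$ is Stein, contradicting \ref{subPf}. This proves (2). \qed

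\end{document}
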